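\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{introtheorem}{Theorem}
\newtheorem{introcor}[introtheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\acl}{\operatorname{acl}}
\newcommand{\dcl}{\operatorname{dcl}}
\newcommand{\Cb}{\operatorname{Cb}}
\newcommand{\dprk}{\operatorname{dprk}}
\newcommand{\CM}{\mathcal M}
\newcommand{\CK}{\mathcal K}
\newcommand{\CO}{\mathcal O}
\newcommand{\bk}{\mathbf k}
\newcommand{\rd}{\mathrm d}

\title{Zilber's Trichotomy for Relics of Valued Fields and O-minimal Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
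We prove the Zilber trichotomy for all strongly minimal structures interpreted in algebraically closed valued fields, in every characteristic and on every imaginary sort. We also prove it for strongly minimal structures interpreted in o-minimal structures, as conjectured by Peterzil, and for those definable in $1$-h-minimal fields. The last two results follow from one abstract theorem on Hausdorff geometric structures. It produces a field directly, in any dimension, and assumes neither purity of ramification nor that tangent intersections are multiple. As a further application, every strongly minimal structure interpreted in a $p$-adically closed field is locally modular.
\end{abstract}

\maketitle

\section{Introduction}

Castle, Hasson and Ye \cite{CHY} proved Zilber's trichotomy for strongly minimal relics on the real sorts of an algebraically closed valued field (ACVF). They reached the imaginary sorts in residue characteristic $0$, and otherwise only under an unproved hypothesis on $K/\CO$. Our first result has no such restriction.

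\begin{introtheorem}\label{T:acvf}
Let $\CK$ be an algebraically closed valued field, with residue field $\bk$, and let $\CM$ be a strongly minimal $\CK$-relic. If $\CM$ is not locally modular, then $\CM$ interprets a field $\CK$-definably isomorphic to $K$ or to $\bk$.
\end{introtheorem}

Here a \emph{$\CK$-relic} is a structure $\CM=(M,\dots)$ whose universe and basic relations are interpretable in $\CK$. It is a \emph{definable} relic if $M\subset K^n$ for some $n$. Theorem \ref{T:acvf} completes the problem raised by Kowalski and Randriambololona \cite{KR}.

The second result leaves the algebraically closed setting. Recall that the $1$-h-minimal fields of \cite{HM1,HM2} include all Henselian valued fields of characteristic $0$, and their analytic expansions.

\begin{introtheorem}\label{T:tame}
Let $\CK$ be an o-minimal expansion of a real closed field, or a $1$-h-minimal valued field. Let $\CM$ be a non-locally modular strongly minimal definable $\CK$-relic. Then $K$ is algebraically closed or real closed, and $\CM$ interprets a field $\CK$-definably isomorphic to $K^{\mathrm{alg}}$.
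\end{introtheorem}

\begin{introcor}\label{C:main}
Let $\CM$ be a strongly minimal relic, not necessarily definable, of a structure $\CK$.
\begin{enumerate}
\item If $\CK$ is a densely ordered o-minimal structure or a real closed valued field, then $\CM$ is locally modular or interprets an algebraically closed field.
\item If $\CK$ is a $p$-adically closed field, then $\CM$ is locally modular.
\end{enumerate}
\end{introcor}

The o-minimal statement is Peterzil's conjecture. Hasson, Onshuus and Peterzil \cite{HOPe} proved it for universes of dimension $1$. Over o-minimal fields, Castle \cite{Cas} proved it in dimension at least $3$, and Eleftheriou, Hasson and Peterzil \cite{EHP} proved it for groups of dimension $2$. Castle and Hasson \cite{CH} reduced the conjecture to o-minimal fields, and obtained the same restriction on dimension in $T$-convex fields. This left open the two-dimensional case without a group. Our proof does not distinguish between dimensions, and from these works it uses only the reductions in \cite{CH}.

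For $1$-h-minimal fields, Theorem \ref{T:tame} confirms the expectation in \cite{CHY} that non-locally modular relics occur only over algebraically closed and real closed fields. The word ``definable'' cannot be dropped in that generality: the residue field may carry arbitrary extra structure, including Hrushovski's counterexample \cite{Hr}.

Theorem \ref{T:tame} comes from an abstract statement. A \emph{Taylor field} (Definition \ref{D:taylor}) is an ordered or valued field of characteristic $0$ that is a Hausdorff geometric structure with enough open maps, and that satisfies Taylor's formula at generic points and a fixed point theorem.

\begin{introtheorem}\label{T:abstract}
Every non-locally modular strongly minimal definable relic of a Taylor field interprets an algebraically closed field.
\end{introtheorem}

The abstract theorem of \cite{CHY} assumes ramification purity and the axiom TIMI (``tangent intersections are multiple intersections''), and produces a group. The one in \cite{CH} produces a field, assuming TIMI and $\dim M=1$. Theorem \ref{T:abstract} needs none of these assumptions. It is confined to characteristic $0$, and we do not treat proper expansions of ACVF in positive characteristic.

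\subsection{Strategy of proof}
Sections \ref{S:taylor}--\ref{S:field} prove Theorem \ref{T:abstract}. We start from the theorem of \cite{CHY}, which builds on \cite{Cas0}, that $\CM$ detects multiple intersections of plane curves. When $\dim M>1$, it is not clear that two curves with the same derivative at a point meet there multiply. We therefore change the notion of slope. We restrict the curves through a point to a generic line, move their parameter along a generic arc, and record the resulting power series to a high order. This imposes exactly $\dim M$ conditions on the parameter. Newton's method shows that two curves with the same series have a multiple intersection. A canonical base, used as in \cite[\S 7]{CHY}, then gives an element of $M$ that serves as the slope. The computation with arcs is modelled on the key lemma behind the change of variables formula of Denef and Loeser \cite{DL}.

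We then apply a sequence of independent two-variable transformations to a curve. They induce correspondences between slopes, and these depend only on jets of bounded order. A rank stabilization argument, of the kind familiar from pseudolinear strongly minimal sets (see \cite[Chapter 5]{Pil}), gives a group configuration. First derivatives show that its rank is at least $2$, so it gives a field.

Section \ref{S:imag} treats imaginaries and is independent of Sections \ref{S:taylor}--\ref{S:field}. Like \cite[\S 12]{CHY}, it uses the four distinguished sorts of \cite{HHP}. We exclude $\Gamma$ and $K/\CO$ by a two-cardinal argument, which bypasses the question of local linearity. Section \ref{S:main} collects the results.

\section{Preliminaries}\label{S:prelim}

Throughout, $\CK$ is sufficiently saturated and homogeneous, parameter sets are small, and $\CM$ is a non-locally modular strongly minimal $\CK$-relic. Our conclusions are witnessed by first-order statements, so the saturation is harmless. After passing to a reduct of $\CM$ and naming constants, we assume that:
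\begin{itemize}
\item the language of $\CM$ is countable and $\acl_\CM(\emptyset)$ is infinite;
\item the $\emptyset$-definable sets of $\CM$ are $\emptyset$-definable in $\CK$;
\item $\CM$ has a $\emptyset$-definable excellent family, as defined below.
\end{itemize}
The terms $\acl$, $\dim$, \emph{generic} and \emph{independent} refer to $\CK$. We write $\rk$ for Morley rank in $\CM$, and $\Cb(a/B)$ for the canonical base of the strong type of $a$ over $B$ in $\CM$. Every imaginary of $\CM$ is $\CM$-interalgebraic with a finite tuple from $M$, and we treat canonical bases as such tuples.

\subsection{Strongly minimal structures}
We follow \cite[\S 2.2]{CHY}. A \emph{plane curve} is an $\CM$-definable subset of $M^2$ of rank $1$. It is \emph{non-trivial} if both projections are finite-to-one. An $\CM$-definable family $\{C_t:t\in T\}$ of plane curves is \emph{almost faithful} if each $C_t$ has infinite intersection with only finitely many $C_{t'}$. It is \emph{standard} of rank $k$ if, in addition, $T\subset M^k$ has rank $k$ and the curves through any one point form a set of smaller rank. It is \emph{excellent} if moreover $k=2$, each $C_t$ is non-trivial, and the parameters of the curves through any one point form a non-trivial plane curve or the empty set. Non-local modularity provides excellent families, and standard families of arbitrarily large rank.

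\begin{fact}[Hrushovski]\label{F:config}
Suppose the following hold in $\CM$, over a set $B$.
\begin{enumerate}
\item The tuples $b_{12},b_{23},b_{13}$ have rank $r$. Any two are independent, and the third is algebraic over them.
\item Each of $e_1,e_2,e_3$ has rank $1$ and is independent from $b_{12}b_{23}b_{13}$.
\item For $i<j$, the elements $e_i,e_j$ are interalgebraic over $b_{ij}$, and $b_{ij}$ is interalgebraic with $\Cb(e_ie_j/Bb_{ij})$.
\end{enumerate}
If $r\ge2$, then $\CM$ interprets an algebraically closed field.
\end{fact}

This combines the group configuration theorem with the classification of connected groups acting faithfully and transitively on a strongly minimal set. See \cite[Chapter 5, \S 4 and Chapter 1, \S 6]{Pil}.

\subsection{Hausdorff geometric structures}
In this subsection $\CK$ is a Hausdorff geometric structure with enough open maps \cite[Definitions 3.1 and 3.25]{CHY}, $\CM$ is a definable relic, and $d=\dim M$.

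We always have $\dim(a/B)\le d\cdot\rk(a/B)$. Call a subset of $M$ \emph{coherent} if it is $\CM$-algebraic over a set of independent generic elements of $M$. If $aB$ is coherent, then $\dim(a/B)=d\cdot \rk(a/B)$ \cite[Lemmas 4.11 and 4.13]{CHY}. Thus, inside a coherent set, $\CK$ and $\CM$ agree on algebraicity and independence. We use this without comment.

\begin{fact}[{\cite[Lemma 6.8]{CHY}}]\label{F:standard}
Let $C$ be a strongly minimal plane curve whose canonical base is coherent and has rank $k\geq1$. Then there are a $\emptyset$-definable standard family $\{C_t:t\in T\}$ and a generic $t\in T$ such that $C\setminus C_t$ is finite.
\end{fact}

By almost faithfulness, this $t$ is $\CM$-interalgebraic with the canonical base of $C$.

\begin{fact}[{\cite[Theorems 4.10 and 6.10]{CHY}}]\label{F:multiple}
Let $\{C_t:t\in T\}$ be a $\emptyset$-definable standard family. Let $z\in M^2$ and $t,t^*\in T$ each be generic, with $(z,t)$ and $(z,t^*)$ generic in the graph of the family. Suppose every neighborhood of $(z,z,t,t^*)$ contains a point $(z',z'',t',t'')$ with $z'\ne z''$ and $z',z''\in C_{t'}\cap C_{t''}$. Then $t$ and $t^*$ are $\CM$-dependent over $\emptyset$.
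\end{fact}

The next lemma locates canonical bases over parameters that are not visible to $\CM$.

\begin{lemma}\label{L:cb}
Let $a$ be a tuple from $M$, let $B\subset M$, and let $Z\subset K$. If
\[\dim(a/Z)=\dim(a/BZ)=d\cdot\rk(a/B),\]
then $\Cb(a/B)\in\acl(Z)$.
\end{lemma}
\begin{proof}
Let $a_1,a_2,\dots$ be conjugates of $a$ over $\acl(BZ)$, independent over $BZ$. By the second equality they are $\CM$-independent over $B$, so they form a Morley sequence in $\CM$. Hence $\Cb(a/B)\in\acl(a_1\dots a_n)$ for some $n$. By the first equality, $a_1\dots a_n$ is independent from $B$ over $Z$. Since also $\Cb(a/B)\in\acl(B)$, the lemma follows.
\end{proof}

\section{Taylor Fields}\label{S:taylor}

Let $\CK$ expand a field of characteristic $0$. Let $|\cdot|$ be either the absolute value of a $\emptyset$-definable field ordering, or a $\emptyset$-definable non-trivial valuation written multiplicatively. On $K^n$ we use the maximum norm. The constants implicit in $O(\cdot)$ are taken from $|K|$.

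A definable function $f$ is \emph{smooth at $a\in K^n$} if the following hold. Each iterated partial derivative $g$ of $f$, including $f$ itself, exists near $a$ and does not depend on the order of differentiation. Moreover, for each such $g$ and each $r$,
\[g(z+h)=\sum_{|\beta|\le r}\frac{\partial^\beta g(z)}{\beta!}h^\beta+O(|h|^{r+1})\]
uniformly for $z$ and $z+h$ in some neighborhood of $a$. Smooth germs are closed under composition and differentiation, and these operations commute with taking Taylor series.

\begin{definition}\label{D:taylor}
We call $\CK$ a \emph{Taylor field} if:
\begin{enumerate}
\item[(T1)] With the topology of $|\cdot|$, it is a Hausdorff geometric structure with enough open maps.
\item[(T2)] Every $A$-definable function $K^n\to K$ is smooth at every point generic over $A$.
\item[(T3)] For some $\epsilon>0$, every definable $\epsilon$-Lipschitz map from a closed ball in $K^n$ to itself has a fixed point.
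\end{enumerate}
\end{definition}

\begin{lemma}\label{L:examples}
O-minimal expansions of real closed fields and $1$-h-minimal fields are Taylor fields.
\end{lemma}
\begin{proof}
(T1) is \cite[Theorem 9.4 and Proposition 3.40]{CHY}. In the o-minimal case, (T2) follows from $C^r$ cell decomposition and Taylor's formula \cite[Chapter 7]{vdD}. For (T3), take $\epsilon=1/2$ and minimize $|f(z)-z|$ over the ball. In the $1$-h-minimal case, in any residue characteristic, (T2) is proved in \cite[\S 3]{AH}, and (T3) is the fixed point theorem of \cite[\S 4]{AH}.
\end{proof}

\begin{assumption}
\textbf{Until the end of Section \ref{S:field}, $\CK$ is a Taylor field, $\CM$ is a definable relic, and $d=\dim M$.}
\end{assumption}

Let $a\in K^n$ be generic over $A$, and let $b\in\acl(Aa)$ be a tuple. Choose an $A$-definable set containing $(a,b)$ and having finite fibers over $K^n$. By the generic local homeomorphism property \cite[Definition 3.1(5)]{CHY}, near $(a,b)$ this set is the graph of a continuous function $f$. Taking unions shows that the germ of $f$ at $a$ does not depend on the set. We call it the \emph{germ of $b$ as a function of $a$ over $A$}, and we write $\rd b$ for its differential at $a$.

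The germ can be cut out by a small ball whose center and radius are generic over $Aa$, so it is smooth by (T2). It is the only germ that is continuous at $a$, has value $b$, and has its graph in an $A$-definable set with finite fibers. This characterization gives the following rules.
\begin{itemize}
\item An $A$-definable property of $(a,b)$ holds of $(a',f(a'))$ for all $a'$ near $a$.
\item Such germs compose, and do not change when $A$ is enlarged independently of $a$.
\item Each partial derivative of $f$ is the germ of its own value at $a$, and that value lies in $\dcl(Aab)$.
\end{itemize}

\begin{lemma}\label{L:rank}
For $b,c\in\acl(Aa)$, the rank of $\rd b$ is $\dim(b/A)$, and $\dim(c/Ab)=\dim_K\rd c(\ker\rd b)$. In particular, $c\in\acl(Ab)$ if and only if $\ker\rd b\subset\ker\rd c$. If $\rd b=0$, then the germ of $b$ is constant.
\end{lemma}
\begin{proof}
Extend a basis $b'$ of $b$ over $A$ to a basis $a'$ of $\acl(Aa)$ over $A$. The germs expressing $a$ and $a'$ in terms of each other are mutually inverse, so $\rd a'$ is invertible. Thus $\rd b'$ has rank $\dim(b/A)$. So does $\rd b$, since $b$ is a function of $b'$. Now apply this to $(b,c)$ and subtract. If $\rd b=0$, then $b\in\acl(A)$, so its germ is constant.
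\end{proof}

For each generic point of $M$ that we meet, we choose $d$ of its coordinates forming a basis. They are local coordinates on $M$, and we use them without change of notation. Conjugate points get the same choice.

\section{Detecting Slopes}\label{S:slopes}

\subsection{Pointed curves}
A \emph{pointed curve} is a triple $(t,x,y)$, where $t$ is a generic parameter in a $\emptyset$-definable standard family of rank $k\ge2$, $x\in M$ is generic over $t$, and $(x,y)\in C_t$.

Such a triple is coherent, and $t$ is $\CM$-interalgebraic with $\Cb(xy/t)$. Hence $(x,y)$ is generic in $M^2$, and $\rk(t/xy)=k-1$. Let $F$ be the germ of $y$ as a function of $(t,x)$. Since $y$ is generic over $x$, the matrix $\partial_tF(t,x)$ has rank $d$. The \emph{derivative} of the pointed curve is the $d\times d$ matrix $\sigma=\partial_xF(t,x)$.

\begin{lemma}\label{L:transverse}
Let $Z\supset\{x,y\}$ be independent from $t$ over $xy$. If $\eta\in K^d$ is non-zero and $\eta\in\acl(Z)$, then $\sigma\eta\notin\acl(Z)$.
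\end{lemma}
\begin{proof}
Let $t^*$ be a conjugate of $t$ over $\acl(Z)$, independent from $t$ over $Z$. Let $F^*$ and $\sigma^*$ be the conjugate germ and derivative. Then $\dim(tt^*xy)=2kd$. As $t^*\notin\acl(t)$, the set $C_t\cap C_{t^*}$ is finite. So $(t,t^*)$ is generic, and $x$ is a function of $t$ over $t^*$. Differentiating the identity $F(t,x)=F^*(t^*,x)$ in $t$ gives
\[\partial_tF+(\sigma-\sigma^*)\,\rd x=0.\]
Since $\partial_tF$ has rank $d$, the matrix $\sigma-\sigma^*$ is invertible. But $\sigma\eta\in\acl(Z)$ would give $\sigma\eta=\sigma^*\eta$.
\end{proof}

\subsection{The lattice of variations}
Let $\xi\in K^d$ be generic over $tx$. Write
\[a(s)=y+a_1s+a_2s^2+\cdots\in K[[s]]^d\]
for the Taylor series of $s\mapsto F(t,x+s\xi)$. In particular $a_1=\sigma\xi$. We regard elements of $\acl(tx\xi)$ as functions of $t$ over $x\xi$. Put $V=\ker\rd y$, a space of dimension $(k-1)d$. For $v\in V$, put $\rd a(v)=\sum_n\rd a_n(v)s^n$. Let
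\[\Lambda\subset sK[[s]]^d\]
be the $K[[s]]$-module generated by these series, and let $\mu$ be the length of $K[[s]]^d/\Lambda$.

\begin{lemma}\label{L:finite}
The number $\mu$ is finite.
\end{lemma}
\begin{proof}
Let $\Phi(x')=\partial_tF(t,x')$, and let $\omega(x')$ be the exterior product of the $d$ rows of $\Phi(x')$. Let $W$ be the $K$-span of the values at $x$ of all partial derivatives of $\omega$, of all orders $\ge0$.

We claim that $\omega(x')\in W$ for $x'$ near $x$. Choose a finite list $\Omega$ of partial derivatives of $\omega$ whose values at $x$ form a basis of $W$. At $x$, this list is linearly independent, and its span contains $\omega$ and the first partial derivatives of the members of $\Omega$. Since $x$ is generic over $t$, the same holds near $x$. So each first partial derivative of $\bigwedge\Omega$ is a scalar multiple of $\bigwedge\Omega$. The ratios of the coordinates of $\bigwedge\Omega$ therefore have zero differential, and are constant near $x$ by Lemma \ref{L:rank}. Thus the span of $\Omega$ is constant near $x$, which proves the claim.

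Now take $x'$ near $x$ and generic over $tx$, and put $y'=F(t,x')$. Then $(x',y')$ lies on the same stationary component of $C_t$ as $(x,y)$. If $\rk(x'y'/xy)=1$, the canonical base of this component lies in $\acl_\CM(xy)$, contrary to $\rk(t/xy)\geq1$. Hence $\dim(yy'/xx')=2d$. By Lemma \ref{L:rank}, $\omega(x)\wedge\omega(x')\ne0$.

By the claim, $\omega(x)\wedge W\ne0$. So the Taylor series of $\omega(x)\wedge\omega(x+h)$ in $h$ is non-zero. Its coefficients lie in $\acl(tx)$, so it remains non-zero after substituting $h=s\xi$. This says that the Taylor series of $\Phi(x+s\xi)$, restricted to $V=\ker\Phi(x)$, has a non-zero $d\times d$ minor. That restriction is the map $v\mapsto\rd a(v)$.
\end{proof}

\subsection{Slopes in $\CM$}
The following proposition replaces TIMI.

\begin{proposition}\label{P:slope}
There is $e\in M\cap\acl_\CM(tx)$ with $\rk(e/xy)=1$ such that:
\begin{enumerate}
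\item For $v\in V$, we have $\rd e(v)=0$ if and only if $\rd a(v)\in s\Lambda$.
\item $a_1\in\acl(xy\xi e)\setminus\acl(xy\xi)$.
\item $e\in\acl(xy\xi a_1\dots a_\mu)$.
\end{enumerate}
\end{proposition}

We call such an $e$ a \emph{slope} of the pointed curve.

\begin{proof}
Put $A=\{x,y,\xi\}$ and $m=(k-1)d$.

\medskip\noindent\textbf{Step I: factoring the Jacobian.}
Let $u\in K^m$ be a basis of $t$ over $A$, chosen among its coordinates. Let $t(\cdot)$ be the germ of $t$ as a function of $u$ over $A$. Its differential identifies $K^m$ with $V$. The function
\[Y(u',s)=F(t(u'),x+s\xi)\]
is smooth at $(u,0)$, and $Y(u',0)=y$. Let $J$ be the Taylor series of $\partial_{u'}Y$. It is a $d\times m$ matrix over $K[[u'-u,s]]$. The columns of $J(u,s)$ generate $\Lambda$, so $\mu$ is the least order of a $d\times d$ minor of $J(u,s)$.

Consider the coefficient of $s^n$ in a $d\times d$ minor of $J$. It is a series in $u'-u$, namely the Taylor series of the germ over $A$ of its own constant term. For $n<\mu$ that term is $0$, so the whole series is $0$. Hence every such minor is divisible by $s^\mu$.

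Choose $d$ columns of $J$, forming a matrix $L$, such that $\det L(u,s)$ has order $\mu$. Then $\det L$ is $s^\mu$ times a unit. By Cramer's rule,
\[J=LQ\]
for a matrix $Q$ over $K[[u'-u,s]]$. If $\iota:K^d\to K^m$ is the inclusion of the chosen coordinates, then $Q\iota=I$. So the constant term $Q_0$ of $Q$ has rank $d$, and $\Lambda=L(u,s)K[[s]]^d$. Therefore
\begin{equation}\label{E:kernel}
\rd a(v)\in s\Lambda\iff Q_0v=0.
\end{equation}

\medskip\noindent\textbf{Step II: a generic arc.}
Put $N=2\mu+1$. Choose $u_1,\dots,u_N\in K^m$ so that $\pi=(u,u_1,\dots,u_N)$ is generic over $A$. Put
\[P(s)=u+u_1s+\dots+u_Ns^N.\]
Let $w\in\acl(A\pi)$ be the tuple of Taylor coefficients of $s\mapsto Y(P(s),s)$ of order at most $N$. Tangent vectors at $\pi$ are polynomials $\delta(s)$ of degree at most $N$ with coefficients in $K^m$. By the chain rule,
\[\rd w(\delta)=L(P(s),s)\,Q(P(s),s)\,\delta(s)\pmod{s^{N+1}}.\]
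If this vanishes, then $Q(P(s),s)\delta(s)\equiv0\pmod{s^{N+1-\mu}}$, and so $Q_0\delta(0)=0$. Conversely, suppose $Q_0v=0$. Then the truncation of $v-\iota Q(P(s),s)v$ lies in $\ker\rd w$ and has constant term $v$. Thus
\begin{equation}\label{E:projection}
\{\delta(0):\delta\in\ker\rd w\}=\ker Q_0.
\end{equation}
By Lemma \ref{L:rank}, $\dim(t/Aw)=m-d$.

Let $(\pi^*,t^*)$ be a conjugate of $(\pi,t)$ over $Aw$, independent from $\pi$ over $Aw$. We mark the conjugate objects with a star.

\medskip\noindent\textbf{Step III: a multiple intersection.}
For small $s\ne0$ and small $\eta\in K^d$, put
\[G_s(\eta)=Y^*(P^*(s)+\iota\eta,s)-Y(P(s),s),\]
and let $D_s$ be the derivative of $G_s$ at $0$. Since $w^*=w$, we have $G_s(0)=O(|s|^{N+1})$. The Taylor series of $D_s$ is $L^*(P^*(s),s)$, whose determinant has order $\mu$. So $D_s^{-1}=O(|s|^{-\mu})$. By smoothness, for $|\eta|,|\eta'|\le|s|^{\mu+1}$ we have
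\[G_s(\eta)-G_s(\eta')-D_s(\eta-\eta')=O(|s|^{\mu+1}|\eta-\eta'|).\]
Consider the map $\eta\mapsto\eta-D_s^{-1}G_s(\eta)$ on the ball $|\eta|\le|s|^{\mu+1}$. It has Lipschitz constant $O(|s|)$, and its value at $0$ is $O(|s|^{\mu+2})$. For small $s$ it therefore maps the ball to itself, and by (T3) it has a fixed point $\eta_s$. Then $G_s(\eta_s)=0$.

The curves with parameters $t(P(s))$ and $t^*(P^*(s)+\iota\eta_s)$ now share the two distinct points
\[(x,y)\quad\text{and}\quad(x+s\xi,\,Y(P(s),s)).\]
As $s\to0$, the parameters tend to $t$ and $t^*$, and the second point tends to the first. By Fact \ref{F:multiple}, $\rk(tt^*)<2k$.

It follows that $\rk(t^*/txy)\le k-2$. Indeed, otherwise $\rk(tt^*xy)=2k$, so $(x,y)\notin\acl_\CM(tt^*)$. Then $C_t\cap C_{t^*}$ is infinite, so $t^*\in\acl_\CM(t)$. This contradicts $\rk(t^*/txy)=k-1\ge1$.

\medskip\noindent\textbf{Step IV: the canonical base.}
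We have
\[m-d=\dim(t^*/Aw)=\dim(t^*/Awt)\le d\cdot\rk(t^*/txy)\le m-d.\]
By Lemma \ref{L:cb}, $\Cb(t^*/txy)\in\acl(Aw)$. This tuple is not $\CM$-algebraic over $xy$, because $\rk(t^*/xy)=k-1$. Let $e\in M$ be one of its entries lying outside $\acl_\CM(xy)$.

Then $e\in\acl_\CM(tx)$ and $\dim(e/A)=d$. So $\rd e$ has rank $d$ on $V$. Since $e\in\acl(Aw)$, \eqref{E:projection} shows that $\rd e$ vanishes on $\ker Q_0$, which has codimension $d$ in $V$. Hence $V\cap\ker\rd e=\ker Q_0$, and (1) follows from \eqref{E:kernel}.

Finally,
\[s^{\mu+1}K[[s]]^d\subset s\Lambda\subset s^2K[[s]]^d.\]
By (1) and Lemma \ref{L:rank}, the first inclusion gives (3), and the second gives $a_1\in\acl(Ae)$. Lemma \ref{L:transverse} gives $a_1\notin\acl(A)$.
\end{proof}

\section{Interpreting a Field}\label{S:field}

\subsection{A chain of curves}
Fix a $\emptyset$-definable excellent family $\{E_h\}$, and a pointed curve $(t_0,x,y_0)$ in it. Choose $c_i=(h_i,q_i)\in M^2\times M$, for $i\geq1$, so that $t_0,x,c_1,c_2,\dots$ are independent generic tuples. Choose $p_i$ and $y_i$ inductively so that
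\[(x,p_i)\in E_{h_i},\qquad f_i=(p_i,q_i),\qquad (y_{i-1},y_i)\in E_{f_i}.\]
Both $(h_i,x,p_i)$ and $(f_i,y_{i-1},y_i)$ are pointed curves. Also, $y_{i-1}$ and $y_i$ are $\CM$-interalgebraic over $c_ix$.

Suppose a pointed curve $(t_{i-1},x,y_{i-1})$ has been defined, with $t_{i-1}\in\acl_\CM(t_0c_1\dots c_{i-1})$. The pairs $(x,y_{i-1})$ and $(x,y_i)$ are $\CM$-interalgebraic over $c_i$. So $\Cb(xy_i/t_{i-1}c_i)$ is $\CM$-interalgebraic with $t_{i-1}$ over $c_i$, and hence has rank at least $2$. Fact \ref{F:standard} gives a pointed curve $(t_i,x,y_i)$ with $t_i\in\acl_\CM(t_{i-1}c_i)$.

All these tuples lie in one coherent set. Fix $\xi\in K^d$ generic over it. For the $i$th pointed curve, write $F_i,a^i,V_i,\Lambda_i,\mu_i$ for the objects of Section \ref{S:slopes}, and choose a slope $e_i$.

For $i<j$, put $c_{ij}=(c_{i+1},\dots,c_j)$. Let $H_{ij}$ be the germ of $y_j$ as a function of $(x,y_i)$ over $c_{ij}$. Its derivative in $y_i$ is invertible, by Lemma \ref{L:rank}. Uniqueness of germs gives
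\begin{equation}\label{E:chain}
F_j(t_j(t'),x')=H_{ij}(x',F_i(t',x'))
\end{equation}
for $(t',x')$ near $(t_i,x)$. Here $t_j(\cdot)$ is the germ of $t_j$ as a function of $t_i$ over $c_{ij}$.

\begin{lemma}\label{L:stable}
For $i<j$ we have $\mu_j\le\mu_i$. If equality holds, then $e_i$ and $e_j$ are $\CM$-interalgebraic over $c_{ij}xy_i$.
\end{lemma}
\begin{proof}
Let $\theta$ be the differential of $t_j(\cdot)$ at $t_i$. Put $x'=x+s\xi$ in \eqref{E:chain} and differentiate in $t'$. We find that $\theta V_i\subset V_j$, and that
\[\rd a^j(\theta v)=R(s)\,\rd a^i(v)\qquad(v\in V_i),\]
where $R(s)\in\mathrm{GL}_d(K[[s]])$ is the Taylor series of $\partial_yH_{ij}$ along $(x+s\xi,a^i(s))$. So $R(s)\Lambda_i\subset\Lambda_j$, and $\mu_j\le\mu_i$.

If $\mu_j=\mu_i$, then $R(s)\Lambda_i=\Lambda_j$. By Proposition \ref{P:slope}(1), the maps $\rd e_i$ and $\rd e_j\circ\theta$ then have the same kernel on $V_i=\ker\rd y_i$. Now apply Lemma \ref{L:rank} to functions of $t_i$ over $c_{ij}x$.
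\end{proof}

The numbers $\mu_i$ are finite, so they are eventually constant. \textbf{Discarding an initial segment of the chain and renumbering, we assume that $\mu_i=\mu$ for all $i$.} The tuples $t_0,x,c_1,c_2,\dots$ are still independent generics. Put
\[B=\{x,y_0,y_1,\dots\},\qquad \bar c=(c_1,c_2,\dots).\]

\begin{lemma}\label{L:independent}
The tuples $t_0,c_1,c_2,\dots$ are independent over $B$, and $\rk(c_i/B)=2$. Moreover, $\rk(e_i/B\bar c)=1$ for every $i$.
\end{lemma}
\begin{proof}
Let $k=\rk(t_0)$ and $B_n=\{x,y_0,\dots,y_n\}$. We have $\rk(B_n)\le n+2$ and $\rk(t_0/B_n)\le k-1$. For $i\le n$ we have $\rk(c_i/B_n)\le\rk(c_i/xy_{i-1}y_i)=2$. These bounds add up to $k+1+3n$, which is $\rk(t_0xc_1\dots c_n)$. So they are all attained, and $t_0,c_1,\dots,c_n$ are independent over $B_n$. This proves the first sentence.

It also shows that $t_0$ is independent from $B\bar c$ over $xy_0$. Hence $\rk(e_0/B\bar c)=1$, and Lemma \ref{L:stable} gives the same for every $e_i$.
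\end{proof}

For $i<j$, define
\[b_{ij}=\Cb(e_ie_j/Bc_{ij}),\qquad r_{ij}=\rk(b_{ij}/B).\]
The pair $(e_i,e_j)$ has rank $1$ over both $Bc_{ij}$ and $B\bar c$. So $b_{ij}$ is also its canonical base over $B\bar c$, and $e_i,e_j$ are interalgebraic over $Bb_{ij}$.

\begin{lemma}\label{L:triangle}
Let $i<j<l$. Then $b_{ij}$ and $b_{jl}$ are independent over $B$. Each of $b_{ij},b_{jl},b_{il}$ is algebraic over $B$ and the other two. In particular, $r_{il}\ge r_{ij}$.
\end{lemma}
\begin{proof}
The tuples $c_{ij}$ and $c_{jl}$ are independent over $B$, which gives the first statement. Over $B$ and any two of the canonical bases, all of $e_i,e_j,e_l$ are interalgebraic. So their type over $B\bar c$ does not fork over that set, and the third canonical base is algebraic over it. Finally, $r_{il}\ge\rk(b_{il}/Bb_{jl})=\rk(b_{ij}/Bb_{jl})=r_{ij}$.
\end{proof}

\subsection{Bounding the ranks}

\begin{lemma}\label{L:upper}
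For all $i<j$, we have $r_{ij}\le\binom{2d+\mu}{\mu}$.
\end{lemma}
\begin{proof}
Let $\tau\in\acl(Bc_{ij})$ list the Taylor coefficients of $H_{ij}$ of order at most $\mu$. It has length $d\binom{2d+\mu}{\mu}$. Put $Z=B\xi\tau$.

By \eqref{E:chain}, the coefficients $a^j_1,\dots,a^j_\mu$ are polynomials in $\xi$, $\tau$ and $a^i_1,\dots,a^i_\mu$. So Proposition \ref{P:slope}(3) gives $e_i,e_j\in\acl(Zt_i)$. By Lemma \ref{L:independent}, $t_i$ is independent from $\xi c_{ij}$ over $B$, and hence from $c_{ij}$ over $Z$. Therefore
\[\dim(e_ie_j/Z)=\dim(e_ie_j/Zc_{ij})=d=d\cdot\rk(e_ie_j/Bc_{ij}).\]
By Lemma \ref{L:cb}, $b_{ij}\in\acl(Z)$. Thus $d\cdot r_{ij}=\dim(b_{ij}/B\xi)$ is at most the length of $\tau$.
\end{proof}

\begin{lemma}\label{L:lower}
For all $i<j$, we have $r_{ij}\ge2$.
\end{lemma}
\begin{proof}
By Lemma \ref{L:triangle} we may take $j=i+1$. Drop the index $j$ from $c_j,h_j,q_j,p_j,f_j$, and write
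\[b=b_{ij},\qquad \alpha=a^i_1,\qquad \alpha'=a^j_1,\qquad B^+=B\xi.\]
By Proposition \ref{P:slope}(2), $\alpha\in\acl(B^+e_i)$ and $\alpha'\in\acl(B^+e_j)$. The same result shows that $\alpha\notin\acl(B^+c)$, because $e_i$ is independent from $B^+c$ over $xy_i\xi$.

Let $\sigma$ be the derivative of $(h,x,p)$, and let $\rho$ be the derivative of $(f,y_i,y_j)$. Let $S$ be the partial derivative in $p$ of $y_j$, regarded as a function of $(p,q,y_i)$. By excellence, $p\in\acl(qy_iy_j)$, so $S$ is invertible. We have $S,\rho\in\acl(Bf)$, and the chain rule gives
\begin{equation}\label{E:affine}
\alpha'=S\sigma\xi+\rho\alpha.
\end{equation}

The tuple $(h,f)$ is interalgebraic with $c$ over $B$, so it has dimension $2d$ over $B^+e_i$. On the other hand, $\dim(h/xp)=\dim(f/y_iy_j)=d$. It follows that $f$ is independent from $B$ over $y_iy_j$, and that $h$ is independent from $B^+fe_i$ over $xp$. By Lemma \ref{L:transverse}, $\sigma\xi\notin\acl(B^+fe_i)$. By \eqref{E:affine}, $\alpha'\notin\acl(B^+fe_i)$. Since $\alpha'\in\acl(B^+be_i)$, we conclude that $b\notin\acl(Bf)$.

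Suppose now that $r_{ij}\le1$. Then $b$ is independent from $f$ over $B$. Let $(e_i^*,\alpha^*,\alpha'^*)$ be a conjugate of $(e_i,\alpha,\alpha')$ over $\acl(B^+c)$, independent from it over $B^+c$. Put $Z=B^+be_ie_i^*$. The tuple $\xi e_ie_i^*$ is independent from $c$ over $B$, and $b,f\in\acl(Bc)$. So $f$ is independent from $Z$ over $Bb$, hence over $B$, hence over $y_iy_j$.

The vector $\eta=\alpha-\alpha^*$ lies in $\acl(Z)$, and is non-zero because $\alpha\notin\acl(B^+c)$. By \eqref{E:affine},
\[\rho\eta=\alpha'-\alpha'^*\in\acl(Z).\]
This contradicts Lemma \ref{L:transverse} for the pointed curve $(f,y_i,y_j)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:abstract}]
By Lemma \ref{L:upper} and Ramsey's theorem, there are $i<j<l$ with $r_{ij}=r_{jl}=r_{il}=r$. By Lemma \ref{L:triangle}, the tuple $(b_{ij},b_{jl},b_{il})$ has rank $2r$ over $B$, and any two of its entries are independent. By Lemma \ref{L:independent}, each of $e_i,e_j,e_l$ is independent from this tuple over $B$. So these six tuples satisfy (1)--(3) of Fact \ref{F:config}. Lemma \ref{L:lower} gives $r\ge2$.
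\end{proof}

\section{Imaginaries}\label{S:imag}

\begin{assumption}
\textbf{In this section, $\CK$ is an algebraically closed valued field or a $p$-adically closed field, and $M$ is any interpretable set.}
\end{assumption}

We write $v$ for the valuation, now additively, $\CO$ for its ring, $\Gamma$ for the value group, and $\bk$ for the residue field. Algebraic and definable closure are taken in $\CK^{\mathrm{eq}}$. The field $\CK$ is dp-minimal \cite{DGL}, so $M$ has finite dp-rank. A \emph{finite correspondence} between two sets is a definable relation whose two projections are surjective and finite-to-one.

\begin{fact}[{\cite[Proposition 5.5]{HHP}}]\label{F:four}
Every infinite interpretable set has an infinite definable subset in finite correspondence with a subset of $D^n$, for some $n$ and some $D$ among $K$, $\bk$, $\Gamma$ and $K/\CO$.
\end{fact}

We may take $n=1$. Indeed, given a non-algebraic point of the subset of $D^n$, name its coordinates in turn, and stop just before the point becomes algebraic. The point is then interalgebraic with its next coordinate.

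\subsection{Infinite subsets generate}
The next statement is a version of \cite[Corollary 12.18]{CHY} and of a remark at the end of \cite[\S 2]{CH}. We need the parameters to be independent of $X$, so we give a direct proof.

\begin{proposition}\label{P:generate}
There is a finite $A\subset M$ such that $M\subset\acl_\CM(A\cup X)$ for every infinite $\CK$-definable $X\subset M$.
\end{proposition}
\begin{proof}
Take a standard family $\{C_t:t\in T\}$ of rank $n>\dprk(M)$, defined over a finite set $A$. Suppose that $z\in M\setminus\acl_\CM(A\cup X)$. Let $A'$ contain $Az$ and parameters defining $X$. Take $n$ non-constant sequences in $X$ that are mutually indiscernible over $A'$, and let $t\in X^n$ consist of their first terms. Then $\dprk(t/A')\geq n$. Also $t$ is $\CM$-generic in $M^n$ over $A$, so $t\in T$.

Since $n\geq2$, no component of $C_t$ is a vertical line. Since $z\notin\acl_\CM(At)$, there is then $z'$ with $(z,z')\in C_t$. If $t'\in T\cap X^n$ and $(z,z')\in C_{t'}$, then $C_t\cap C_{t'}$ is infinite, because $z\notin\acl_\CM(Att')$. By almost faithfulness there are only finitely many such $t'$. Hence $t\in\acl(A'z')$, and $n\le\dprk(z'/A')\le\dprk(M)$. This is a contradiction.
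\end{proof}

\subsection{Excluding $\Gamma$ and $K/\CO$}

\begin{proposition}\label{P:exclude}
No infinite definable $X\subset M$ is in finite correspondence with a subset of $\Gamma$ or of $K/\CO$.
\end{proposition}
\begin{proof}
Let $D$ be $\Gamma$ or $K/\CO$. For $\delta>0$ in $\Gamma$, put
\[D_\delta=[0,\delta]\quad\text{or}\quad D_\delta=\{z\in K:v(z)\ge-\delta\}/\CO,\]
respectively. Every infinite definable subset of $D$ contains a definable copy of some infinite $D_\gamma$. For $\Gamma$ this follows from quantifier elimination. For $K/\CO$, apply the Swiss cheese decomposition, or $p$-adic cell decomposition, to the preimage in $K$.

So suppose that $X$ is in finite correspondence with an infinite $D_\gamma$. For $0<\delta\le\gamma$, let $X_\delta\subset X$ be the set of points corresponding to points of $D_\delta$. Let $A$ be as in Proposition \ref{P:generate}.

Suppose first that $\CK$ is $p$-adically closed. We argue with finite sets, as in \cite{HHPp}. For standard $\delta$, the set $X_\delta$ is finite, so some element of $M$ lies outside $\acl_\CM(A\cup X_\delta)$. By compactness the same holds for some non-standard $\delta\le\gamma$. This contradicts Proposition \ref{P:generate}.

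Now suppose that $K$ is algebraically closed. Let $K_0$ be a countable model over which all the data are defined, with residue field $\bk_0$. Let $K_1$ be the algebraic closure of $K_0(z_\alpha:\alpha<\omega_1)$, where the values $v(z_\alpha)$ lie in $(0,\gamma)$ and are $\mathbb Q$-linearly independent over $\Gamma(K_0)$. The residue field of $K_1$ is still $\bk_0$. Let $K_2$ be the algebraic closure of $K_1(\zeta)$, where $\delta=v(\zeta)$ is positive and smaller than every positive element of $\Gamma(K_1)$. We may take $K_0\prec K_2\prec\CK$. The set $D_\gamma(K_2)$ is uncountable, and hence so is $M(K_2)$.

We claim that $D_\delta(K_2)$ is countable. The group $\mathbb Q\delta$ is convex in $\Gamma(K_2)$, which settles the case $D=\Gamma$. For the other case, let $w$ be the coarsening of $v$ on $K_2$ by $\mathbb Q\delta$, with valuation ring $\CO_w$ and maximal ideal $\mathfrak m_w$. On $K_1(\zeta)$, it is the Gauss extension of $v|_{K_1}$. So $\CO_w/\mathfrak m_w$ is the algebraic closure of $\bk_0(\bar\zeta)$, and is countable. Since $\mathfrak m_w\subset\CO$, the group $\CO_w/\CO(K_2)$ is countable too. It contains $D_\delta(K_2)$, which proves the claim.

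Thus $X_\delta(K_2)$ is countable, although $X_\delta$ is infinite. By Proposition \ref{P:generate} and compactness, finitely many algebraic formulas witness that $M\subset\acl_\CM(A\cup X_\delta)$. This is a first-order statement over $K_2$, so it holds in $K_2$. Hence $M(K_2)$ is countable, a contradiction.
\end{proof}

\subsection{Reduction to the field sorts}
The rest of the argument follows \cite[Theorem 12.26]{CHY} and \cite[Lemma 2.8]{HOPi}. We include the details.

\begin{theorem}\label{T:embed}
The set $M$ embeds definably into a power of $K$ or of $\bk$.
\end{theorem}
\begin{proof}
Suppose first that some infinite subset of $M$ is in finite correspondence with a subset of $\bk$. Then $K$ is algebraically closed. By Proposition \ref{P:generate}, $M\subset\acl(K_0\cup\bk)$ for a small model $K_0$. Since $\bk$ and $\Gamma$ are orthogonal, every definable map $M^n\to\Gamma$ has finite image. By \cite[Lemma 2.6.2]{HHM}, a set with this property is $\bk$-internal. The field $\bk$ is stably embedded and eliminates imaginaries, so $M$ embeds into a power of $\bk$.

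Otherwise, by Fact \ref{F:four} and Proposition \ref{P:exclude}, every infinite definable subset of $M$ has an infinite subset in finite correspondence with a subset of $K$. Write $M$ as a quotient of a definable subset of $K^l$, over a small model $K_0$. Fix $m\in M$. Let $W$ be the Zariski closure of the class $m$, and let $c\in\dcl(K_0m)$ be a tuple from $K$ coding $W$.

We claim that $m\in\acl(K_0c)$. If not, the definable set of classes that are contained in $W$ and have dimension $\dim W$ is infinite. So infinitely many of these classes are in finite correspondence with a subset of $K$. Consider the pairs $(a,b)$ such that $b\in K$ corresponds to the class of $a$. They form a definable set of dimension $\dim W+1$ that projects finite-to-one into $W$. This is impossible, and the claim follows.

The field $K\cap\acl(K_0c)$ is an elementary submodel of $\CK$. So $m\in\dcl(K_0c')$ for some tuple $c'$ from this field. The tuple $c'$ has finitely many conjugates over $K_0m$, and this finite set is coded by a tuple $c''$ from $K$. Then $m$ and $c''$ are interdefinable over $K_0$. By compactness, $M$ embeds into a power of $K$.
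\end{proof}

\section{Proofs of the Main Theorems}\label{S:main}

\begin{proof}[Proof of Theorem \ref{T:acvf}]
By Theorem \ref{T:embed}, we may assume that $M\subset K^n$ or $M\subset\bk^n$. A non-locally modular strongly minimal definable relic of an algebraically closed valued field interprets a definably isomorphic copy of that field \cite[Theorem 11.5]{CHY}; this result relies on \cite{HOPi}. It settles the first case. In the second case, $\CM$ is a relic of the stably embedded pure field $\bk$. Expanding $\bk$ by a non-trivial valuation as in \cite[Corollary 11.6]{CHY}, the trichotomy for algebraically closed fields gives a definably isomorphic copy of $\bk$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:tame}]
By Lemma \ref{L:examples} and Theorem \ref{T:abstract}, $\CM$ interprets an algebraically closed field $F$. The structure $\CM$ weakly eliminates imaginaries, and finite sets of tuples are coded in the field $K$. So $F$ is $\CK$-definably isomorphic to a definable field. Every infinite field definable in $\CK$ is definably isomorphic to a finite extension of $K$, by \cite{OPP} in the o-minimal case and by \cite{AH} in the $1$-h-minimal case. Hence $F\cong K^{\mathrm{alg}}$ definably. By the Artin--Schreier theorem, $K$ is algebraically closed or real closed.
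\end{proof}

\begin{proof}[Proof of Corollary \ref{C:main}]
(1) O-minimal fields eliminate imaginaries, so Theorem \ref{T:tame} covers all of their relics. By \cite[\S 3]{CH}, the trichotomy for relics of o-minimal fields implies it for relics of all densely ordered o-minimal structures. By \cite[\S 4]{CH}, a non-locally modular strongly minimal relic of a real closed valued field embeds definably into a power of the field or of the residue field. The former is $1$-h-minimal, and the latter is a stably embedded pure real closed field. Theorem \ref{T:tame} applies to both.

(2) Suppose $\CM$ is not locally modular. The residue field is finite, so by Theorem \ref{T:embed} we may assume that $\CM$ is a definable relic. A $p$-adically closed field is $1$-h-minimal, and is neither algebraically closed nor real closed. This contradicts Theorem \ref{T:tame}.
\end{proof}

\end{document}
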